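\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theoremspecial}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{parag}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Reduction of polynomials in two variables]{Reduction of polynomials in two variables\\ by standard birational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\C^2\to\C$ be a primitive polynomial whose generic fiber has genus $g$.
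We prove that $f$ is obtained from a variable if $g=0$, and from a polynomial of degree at most $(12g)^3$ if $g\ge1$,
by a sequence of explicit birational substitutions in which every intermediate function is a polynomial.
This carries out, in every genus, a program proposed by Cassou-Nogu\`es and Daigle.
The theorem extends to polynomial maps, and gives a factorization of all birational endomorphisms of $\C^2$.
\end{abstract}

\maketitle

\section*{Introduction}

This article shows that all polynomials in two variables of a given genus come from finitely many families.
A polynomial $f\in\C[x,y]$ is \emph{primitive} if its general fiber is irreducible,
and its \emph{genus} $g$ is the geometric genus of that fiber.
When $g=0$, one calls $f$ a \emph{rational polynomial}, or a \emph{field generator}.

The genus does not bound the degree of $f$, even up to automorphisms of $\C^2$.
Explicit descriptions have been obtained for special classes of rational polynomials:
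those of simple type \cite{MS,NN,CDsimple}, those with a $\C^*$-fiber \cite{Kal}, and those of quasi-simple type \cite{Sas}.
The bad field generators of Jan and Russell \cite{Rus} show how intricate the general case is.
Composition with birational morphisms $\C^2\to\C^2$ does not account for the large degrees either,
since there are field generators of arbitrarily high degree that factor through no such morphism other than an automorphism \cite{CDsurvey}.

For arbitrary $g$, Cassou-Nogu\`es and Daigle \cite{CD} decomposed the Newton tree at infinity of $f$ into at most $2g+1$ combs,
whose lengths are not bounded.
They proposed to explain the combs by birational maps, and thereby to derive every polynomial from a simple one.
We prove that such a derivation exists, and we bound the degree of the simple polynomials.

The following birational maps of the plane are used.
\begin{itemize}
\item \emph{De Jonqui\`eres maps}: $(x,y)\mapsto\big(a(y)x+b(y),\,h(y)\big)$,
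where $a\in\C(y)^*$, $b\in\C(y)$ and $h$ is a M\"obius transformation.
They preserve the degree in $x$.
\item \emph{Monomial maps}, given by the matrices in $\mathrm{GL}_2(\Z)$.
\item \emph{Mutations}: $(x,y)\mapsto\big(x\,h(u)^s,\,y\,h(u)^\alpha\big)$,
where $\alpha,s$ are coprime integers, $u=x^\alpha y^{-s}$ and $h\in\C(u)^*$.
\end{itemize}
A \emph{standard map} is a composition $j_1\circ\mu\circ j_2$,
where $j_1,j_2$ are de Jonqui\`eres maps and $\mu$ is a monomial map or a mutation.

\begin{theoremspecial}\label{A}
Let $f\in\C[x,y]$ be a primitive polynomial of genus $g$.
There exist polynomials $f_0,f_1,\dots,f_r=f$ and standard maps $\sigma_1,\dots,\sigma_r$ such that $f_i=f_{i-1}\circ\sigma_i$ for all $i$,
$$
\deg_xf_0=\deg_xf_1<\deg_xf_2<\dots<\deg_xf_r ,
$$
and the following hold.
\begin{enumerate}
\item[(a)] If $g=0$ then $f_0=y$.
\item[(b)] If $g\ge1$ then $\deg f_0\le(12g)^3$ and $\deg_xf_0<(12g)^2$.
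\end{enumerate}
\end{theoremspecial}

Birational maps preserve the genus, so this is a recursive description of the set of all primitive polynomials of genus $g$.
Standard maps generate the Cremona group, by the theorem of Noether and Castelnuovo.
The content of Theorem~\ref{A} is that one reaches a bounded polynomial, stays among polynomials all the way,
and never raises the degree in $x$ while doing so.

Here are two illustrations. Jan's bad field generator of degree $25$ is (see \cite{CDsurvey})
$$
F_J=y(x^8y^4-1)^2+3x^3y^2(x^8y^4-1)+3x^6y^3+x .
$$
Substituting $(x/K,\,yK^3)$ with $K=1+x^3y$ in $y(1-x^4)-x$ gives $y(1+x^3y)^3-x$.
Substituting $(x/H,\,yH^2)$ with $H=x^8y^4-1$ in the latter gives $F_J$.
In genus one, a single mutation turns the cubic $x(x^2+y^2-1)$ into
$$
x^3H^{3\rho}+xy^2H^{\rho-2\alpha}-xH^\rho,\qquad H=1-x^\alpha y^\rho,
$$
for any coprime positive integers $\alpha,\rho$ with $\rho\ge2\alpha$. None of these mutations is a morphism.

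\medskip
\noindent{\bf Some results for polynomial maps.}
The reduction can be applied to several polynomials at once.

\begin{theoremspecial}\label{B}
Let $F:\C^2\to\C^2$ be a dominant polynomial map with $d$ points in its general fiber,
and let $g$ be the genus of the preimage of a general line.
Then $F=F_0\circ\sigma_1\circ\dots\circ\sigma_r$, where the $\sigma_i$ are standard,
all the maps $F_0\circ\sigma_1\circ\dots\circ\sigma_i$ $(0\le i\le r)$ are polynomial,
and $\deg F_0\le\big(2\max(6g,d)\big)^3$.
\end{theoremspecial}

The structure of birational endomorphisms of the plane is a problem that goes back to Abhyankar's seminar in the 1970s.
Automorphisms and the map $(x,xy)$ do not generate them \cite{Dai,CDcomp},
and the algorithm of \cite{SY} recognizes the products of these.
The next statement covers all of them.

\begin{theoremspecial}\label{Cc}
Every birational morphism $\C^2\to\C^2$ is a composition $\sigma_1\circ\dots\circ\sigma_r$ of standard maps
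such that each $\sigma_1\circ\dots\circ\sigma_i$ is a birational morphism $\C^2\to\C^2$.
\end{theoremspecial}

We do not claim that the bounds are optimal, and the bounded model $f_0$ is not unique.

\medskip
\noindent{\bf Strategy and organization of the text.}
We regard $f$ as a polynomial in $x$ over $\C(y)$ and try to lower $m=\deg_xf$.
Sec.~\ref{S1} introduces the tree of divisors along which $f$ has a pole.
Sec.~\ref{S2} proves that a pole of order $N>6g$ has at most two directions containing a pole order not divisible by $N$.
This is the only source of information about the genus.
Sec.~\ref{S3} applies it to the smallest disc containing all roots of $f$ over a point of the $y$-line.
In Sec.~\ref{S4} we reduce to the case where only two such discs matter, and construct the maps that lower $m$.
Sec.~\ref{S5} bounds $f$ when these maps fail, and Sec.~\ref{S6} treats rational polynomials and birational endomorphisms.

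Several ideas come from earlier work.
The estimate of Sec.~\ref{S2} is a form of the Euler characteristic calculus of \cite[Sec.~4]{CD},
and is in the tradition of the bounds on degenerate fibers in \cite{AW}. No result of \cite{CD} is needed in the proofs.
The centering by a Tschirnhausen transformation is as in \cite{AM}.
Lowering the degree of a linear system by Cremona maps is classical (see \cite{CC}),
but that procedure does not keep a multiple line in the system, and so leaves the class of polynomials.
Mutations are borrowed from the theory of Laurent polynomials \cite{ACGK},
where related finiteness theorems were proved for Fano polygons \cite{KNP,Lutz}.
Related maps appear in \cite{BFH} as isomorphisms between complements of affine plane curves.

\section{Preliminaries: polar divisors and discs}\label{S1}

\begin{parag}
We fix a finite-dimensional subspace $V$ of $\C[x,y]$ that contains $1$, has dimension at least $2$,
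and whose general member is irreducible.
Let $g$ be the geometric genus of the curve defined by a general member,
let $d$ be the number of common zeros of two general members, and put
$$
B=\max(6g,d).
$$
The two examples to keep in mind are $V=\langle1,f\rangle$ with $f$ primitive, for which $d=0$,
and $V=\langle1,P,Q\rangle$ with $(P,Q)$ dominant, for which irreducibility is Bertini's theorem.

We view birational maps as changes of coordinates in the field $L=\C(x,y)$, the subspace $V\subset L$ remaining fixed.
Degrees of $V$ are the maxima of the degrees of its members.
\end{parag}

\begin{parag}\label{polar}
By a \emph{divisor} we mean a divisorial valuation $\ord_E$ of $L/\C$ with value group $\Z$,
or the corresponding curve $E$ on a smooth projective model of $L$. Put
$$
N(E)=\max_{0\ne f\in V}(-\ord_Ef)\ \ge0 .
$$
We say that $E$ is \emph{polar} if $N(E)>0$.
A polar divisor is \emph{moving} if the members of $V$ with a pole of order $N(E)$ along $E$ do not all have proportional leading terms.

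By blowing up $\PP^2$ at points at infinity, we get a surface $X$ on which $H=\sum N(E)E$ has simple normal crossings
and $V$ defines a base point free subsystem of $|H|$.
Any finite set of polar divisors can be made to appear on $X$.
A polar divisor $E$ is moving exactly when $H\cdot E>0$, and
\begin{equation}\label{d}
d=H^2=\sum_{E\text{ moving}}N(E)\,(H\cdot E).
\end{equation}
In particular $d$, like $g$, depends only on $V\subset L$, and $N(E)\le d$ for every moving $E$.

The support of $H$ is connected, being the image of the fiber over $\infty$ of a general $f\in V$.
It lies at infinity, so it is a tree of smooth rational curves.
\end{parag}

\begin{definition}
Let $E\ne E'$ be polar divisors. The chain joining $E$ to $E'$ in this tree leaves $E$ at some point $z\in E$,
and we say that $E'$ lies in the \emph{direction} $z$ of $E$.
This is unaffected by blow-ups, hence independent of the model.
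A direction of $E$ is \emph{obstructed} if it contains a polar divisor $E'$ such that $N(E)\nmid N(E')$.
\end{definition}

\begin{parag}\label{discs}
{\bf Discs.} Suppose that the coordinates satisfy $V\subset\C(y)[x]$, and put $m=\deg_xV$.
The divisor $\Sigma$ given by $\ord_\Sigma=-\deg_x$ has $N(\Sigma)=m$, and $y$ is a coordinate on it.

Let $p\in\PP^1$, with local parameter $\tau=y-p$ or $\tau=1/y$.
Let $b\in\C(y)$, and let $r=s/\alpha\in\Q$ be in lowest terms with $\alpha>0$.
Expand $f=\sum f_i(y)(x-b)^i$ and give the term of index $i$ the \emph{weight} $ir-\ord_pf_i$.
The maximal weight, multiplied by $-\alpha$, defines a divisor $D(p,b,r)$,
the \emph{disc} over $p$ with center $b$ and radius $r$.
Let $\psi_p(b,r)$ be the largest weight of a term of a member of $V$. Then
$$
N\big(D(p,b,r)\big)=\alpha\,\psi_p(b,r).
$$
The function $\psi_p(b,\cdot)$ is nonnegative, nondecreasing and convex.
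We have $D(p,b,r)=D(p,b',r)$ whenever $\ord_p(b-b')\ge-r$.
A de Jonqui\`eres change of coordinates takes discs to discs and shifts radii by integers.

For fixed $p$ and $b$, the discs are monomial valuations in $\tau$ and $x-b$.
On toric models they form a chain, ordered by radius, that ends at the point $y=p$ of $\Sigma$.
The curve $D(p,b,r)$ has the coordinate $u=(x-b)^\alpha\tau^s$.
Consequently, if $m\ge1$, the polar discs over $p$ lie in the direction $p$ of $\Sigma$.
Seen from a polar disc $D(p,b,r)$, the smaller polar discs with center $b$ lie in the direction $u=0$,
while $\Sigma$ and all polar discs over points other than $p$ lie in the direction $u=\infty$.
We call the latter direction \emph{outward}.
\end{parag}

\begin{definition}
A disc is \emph{integral} if its radius is an integer and it is not polar.
\end{definition}

Thus $V\subset\C[x,y]$ if and only if the \emph{unit disc} $D(p,0,0)$ is integral for every $p\neq\infty$.

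\begin{lemma}\label{present}
Suppose that $V\subset\C[x,y^{\pm1}]$ and that some non-polar divisor $E$ satisfies $\ord_Ey=\pm1$.
Then $E$ is an integral disc over $0$ or $\infty$, and a de Jonqui\`eres change of coordinates makes $V$ a space of polynomials.
\end{lemma}

\begin{proof}
Replacing $y$ by $1/y$ if necessary, assume that $\ord_Ey=1$.
The integers $\ord_E(x-b)$ with $b\in\C[y^{\pm1}]$ are bounded above.
Otherwise $L$ would embed in $\C((y))$ as a valued field, and the residue field of $E$ would be $\C$.
Let $-r$ be the maximum, attained at $b$.
The residue of $x'=y^r(x-b)$ is not in $\C$, so it is transcendental and $E=D(0,b,r)$.
We have $V\subset\C[x',y^{\pm1}]$, and $E$ is the unit disc over $0$ for $(x',y)$. Hence $V\subset\C[x',y]$.
\end{proof}

\section{Obstructed directions}\label{S2}

\begin{theorem}\label{key}
Let $E$ be a polar divisor with $k$ obstructed directions, and let $N=N(E)$.
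\begin{enumerate}
\item[(a)] $kN\le4N+4g-4$.
\item[(b)] If $k\ge3$ then $N\le6g$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $X$ as in \ref{polar}, containing $E$ and, for each obstructed direction, a divisor that obstructs it.
Take a general $f\in V$ and resolve the pencil $\langle1,f\rangle$.
The fiber $\Phi$ of $f$ over $\infty$ is then a tree of rational curves with normal crossings,
and it contains the components of $H$ with their multiplicities.

Let $\Phi_1,\dots,\Phi_l$ be the branches of $\Phi$ at $E$.
Let $\nu_i$ be the multiplicity of the component of $\Phi_i$ that meets $E$, let $c_i=\gcd(N,\nu_i)$,
and let $t_i$ be the gcd of $N$ and of all multiplicities in $\Phi_i$.
Then $t_i\mid c_i\mid N$, and $\Phi\cdot E=0$ gives $\sum\nu_i\equiv0\pmod N$.

We use the usual decomposition of a smooth fiber close to $\Phi$ (see \cite{AC,EN}).
It is the union of an $N$-sheeted covering of $E$ minus $l$ small discs
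and of compact surfaces $S_1,\dots,S_l$, where $S_i$ lies over $\Phi_i$ and has $c_i$ boundary circles.
The surface $S_i$ has $t_i$ connected components.
Indeed, a tubular neighborhood of $\Phi_i$ is simply connected,
so the first homology of the complement of $\Phi$ in it is generated by meridians.
The fibration $\arg f$ sends these meridians to the multiplicities, up to sign,
and the number of components of its fiber is the index of the subgroup of $\Z$ that they generate.
The same argument for the whole of $\Phi$ gives $\gcd(t_1,\dots,t_l)=1$, because the fibers of $f$ are connected.

Thus $\chi(S_i)\le2t_i-c_i$. Since $2-2g=N(2-l)+\sum\chi(S_i)$, we get
\begin{equation}\label{euler}
2g\ \ge\ 2-2N+\sum_i(N+c_i-2t_i).
\end{equation}
The branches with $t_i=N$ contribute $0$ and satisfy $N\mid\nu_i$, so we discard them.
At least $k$ branches remain, and each contributes at least $N-t_i\ge N/2$. This proves (a).

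For (b) we show that $2g\ge N/3$. This is clear if five or more branches remain.
Suppose that four remain. If two of the $t_i$ are at most $N/3$, then \eqref{euler} gives $2g\ge N/3$.
Otherwise three of them equal $N/2$. The fourth divides $N$ and is coprime to $N/2$, so it is at most $2$, and $2g\ge N/2$.

Suppose that three remain. Put $e_3=\gcd(t_1,t_2)$ and define $e_1,e_2$ similarly.
Then $e_3$ divides $N,\nu_1,\nu_2$, hence $\nu_3$, hence $c_3$, and it is coprime to $t_3$.
So $c_3\ge t_3e_3$, likewise for the other indices, and
$$
2g\ \ge\ N+2+\sum_{i=1}^3t_i(e_i-2).
$$
If two of the $e_i$ exceed $1$, then $2g\ge N/2$.
If all $e_i$ equal $1$ and all $t_i$ exceed $1$, then the $t_i$ are pairwise coprime, each is at most $N/6$, and again $2g\ge N/2$.
In the other cases we may assume that $e_1=e_2=1$ and that $e_3\ge2$ or $t_3=1$. Then $t_3(e_3-2)\ge e_3-2$, so
$$
2g\ \ge\ N-t_1-t_2+\gcd(t_1,t_2).
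$$
The right-hand side is $N/2$ if $t_1=t_2=N/2$.
Otherwise, as $\gcd(t_1,t_2)\ge t_1t_2/N$, it is at least $N(1-t_1/N)(1-t_2/N)\ge N/3$.
\end{proof}

Together with \eqref{d}, this gives the fact that we shall use repeatedly:
\begin{equation}\label{large}
\textit{if $N(E)>B$, then $E$ is not moving and has at most two obstructed directions.}
\end{equation}

\section{Local structure: the top disc}\label{S3}

{\it In this section $V\subset\C(y)[x]$, $m=\deg_xV\ge1$, and $p$ is a point of $\PP^1$.}

\begin{definition}\label{top}
Write $f_i$ for the coefficient of $x^i$ in $f$, and let $n_p=\min_{f\in V}\ord_pf_m$.
Choose $f\in V$ attaining this minimum and put $b_p=-f_{m-1}/(mf_m)$.
We have $\psi_p(b,r)\ge mr-n_p$ for all $b$ and $r$.
For $b=b_p$, equality holds exactly when $r\ge\delta_p$, for some $\delta_p\in\Q$.
The \emph{top disc} over $p$ is $T_p=D(p,b_p,\delta_p)$. We denote the denominator of $\delta_p$ by $\alpha_p$ and put
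$$
\phi_p=\psi_p(b_p,\delta_p)=m\delta_p-n_p,\qquad\text{so that}\quad N(T_p)=\alpha_p\phi_p .
$$
\end{definition}

A de Jonqui\`eres change of coordinates takes top discs to top discs (keep the same $f$), and preserves $\alpha_p$ and $\phi_p$.

\begin{lemma}\label{inside}
If $\phi_p>0$ and $D(p,b,r)$ is not polar, then $r<\delta_p$ and $\ord_p(b-b_p)\ge-\delta_p$.
\end{lemma}

\begin{proof}
The first claim follows from $mr-n_p\le\psi_p(b,r)=0<m\delta_p-n_p$.
Suppose that $\rho=-\ord_p(b-b_p)$ exceeds $\delta_p$. Expand $f$ in powers of $x-b_p$ and evaluate at $x=b$.
The term of degree $m$ dominates all others, so $-\ord_pf(b)=m\rho-n_p>0$.
As $\psi_p(b,r)\ge-\ord_pf(b)$, the disc is polar.
\end{proof}

\begin{parag}\label{neighbors}
{\bf Neighbors.} Assume that $T_p$ is polar and not moving.
Write $\delta=\delta_p=s/\alpha$ and $u=(x-b_p)^\alpha\tau^s$.
The members of $V$ of weight $\phi_p$ share a leading form, which is a constant times a power of $\tau$ times
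$$
(x-b_p)^{k_0}\prod_{c\in\C^*}(u-c)^{k_c},\qquad m=k_0+\alpha\sum_{c\ne0}k_c .
$$
This form is not a monomial, by the minimality of $\delta_p$.
It has no term of degree $m-1$ in $x-b_p$, by the choice of $b_p$.
So $k_0<m$, and if $\alpha=1$ then at least two $c\in\C$ have $k_c>0$.
We define the \emph{neighbors} of $T_p$ as follows.
\begin{itemize}
\item If $\alpha=1$, they are the discs $D(p,\,b_p+c\tau^{-s},\,\delta-1)$, for $c\in\C$ with $k_c>0$.
\item If $\alpha>1$, there is a fraction $\delta^-=\delta-1/(\alpha\alpha^-)$ whose denominator $\alpha^-$ is less than $\alpha$,
and the disc $D(p,b_p,\delta^-)$ is a neighbor.
The others are the divisors $G_c$, for $c\ne0$ with $k_c>0$, defined as follows.
Let $w$ be a monomial in $\tau$ and $x-b_p$ with a simple pole along $T_p$.
Then $u-c$ and $1/w$ are local coordinates at the point $u=c$ of $T_p$ on a toric model,
and $G_c$ is the exceptional divisor of the blow-up of that point.
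\end{itemize}
There are at least two neighbors. They are attached to distinct points $u=c$ of $T_p$ (to $u=0$ in the case of $D(p,b_p,\delta^-)$),
and a polar neighbor lies in the corresponding direction.
\end{parag}

\begin{lemma}\label{nb}
Assume that $T_p$ is polar and not moving, and let $G$ be a neighbor of $T_p$.
\begin{enumerate}
\item[(a)] $N(G)<N(T_p)$.
\item[(b)] If $G$ is a disc then $N(G)>N(T_p)-m$ when $\alpha=1$; and in all cases, $N(G)=0$ implies $N(T_p)<m$.
\item[(c)] If $G=G_c$ and $N(G)=0$, then $\alpha N(T_p)\le m-k_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=1$, and expand at the center of $G$.
Every term of weight $\phi_p$ at radius $\delta$ has degree at least $k_c$, and one has degree $k_c$.
Hence $\phi_p-k_c\le N(G)<\phi_p$. Since $k_c<m$, (a) and (b) follow.

Let $\alpha>1$ and $G=D(p,b_p,\delta^-)$. Then $N(G)\le\alpha^-\phi_p<N(T_p)$.
The term of degree $k_0$ of the leading form gives $\psi_p(b_p,\delta^-)\ge\phi_p-k_0/(\alpha\alpha^-)$.
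So $N(G)=0$ implies $N(T_p)\le k_0<m$.

Let $G=G_c$. Expand each member of $V$ as $\sum_{j\le N(T_p)}a_j(u)w^j$. Then
\begin{equation}\label{Gc}
N(G_c)=\max\,(j-\ord_ca_j),
\end{equation}
the maximum being over all terms of all members.
For $j=N(T_p)$, every nonzero $a_j$ has $\ord_ca_j=k_c\ge1$.
So $N(T_p)-k_c\le N(G_c)<N(T_p)$. As $\alpha k_c\le m-k_0$, we obtain (a) and (c).
\end{proof}

\begin{definition}
The disc $T_p$ is \emph{shallow} if $\phi_p<1$, or if it is polar and not moving and has a non-polar neighbor that is a disc.
It is \emph{mutable} if it is polar and not moving, $\alpha_p>1$, and some neighbor $G_c$ is not polar.
\end{definition}

\begin{proposition}\label{tri}
If $N(T_p)>B$ then one of the following holds:
\begin{enumerate}
\item[(i)] $T_p$ is shallow and $N(T_p)<m$;
\item[(ii)] $T_p$ is mutable and $\alpha_pN(T_p)\le m$;
\item[(iii)] the outward direction of $T_p$ is unobstructed; in particular $N(T_p)\mid m$.
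\end{enumerate}
Consequently $N(T_p)\le\max(B,m)$ for every $p$.
\end{proposition}

\begin{proof}
By \eqref{large}, $T_p$ is not moving. If (iii) fails, at most one of the remaining directions is obstructed.
By Lemma~\ref{nb}(a), a polar neighbor obstructs its direction.
So some neighbor is not polar, and Lemma~\ref{nb}(b,c) gives (i) or (ii).
\end{proof}

\begin{lemma}\label{unob}
If the direction $p$ of $\Sigma$ is unobstructed, then either $T_p$ is integral, or it is moving and $m\mid N(T_p)$.
\end{lemma}

\begin{proof}
By assumption $m$ divides $\psi_p(b,r)$ for all $b$ and all integers $r$. Taking $r$ large, we see that $m\mid n_p$.
If $\delta_p\notin\Z$, then $r=\lfloor\delta_p\rfloor$ satisfies
$$
mr-n_p<\psi_p(b_p,r)\le\phi_p<m(r+1)-n_p ,
$$
which is impossible. So $\delta_p\in\Z$ and $m\mid N(T_p)$.
If $T_p$ were polar and not moving, a neighbor $G$ would satisfy $N(T_p)-m<N(G)<N(T_p)$ by Lemma~\ref{nb}, which is also impossible.
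\end{proof}

\begin{example}\label{Jan}
For $V=\langle1,F_J\rangle$ we have $m=16$, and $T_p$ is the unit disc for $p\ne0,\infty$.
Over $\infty$ we have $\delta=-1/2$, $\phi=1$, and the leading form is $y(u^4-1)^2$ with $u=x^2y$. This disc is mutable.
Over $0$ we have $\delta=\phi=3/5$, and the leading form is $x(x^5y^3+1)^3$. This disc is shallow.
\end{example}

\section{Global structure: first steps}\label{S4}

\begin{definition}
Suppose that $V\subset\C[x,y]$. We say that $V$ is \emph{minimal}
if no standard change of coordinates makes $V$ a space of polynomials of smaller degree in $x$.
\end{definition}

{\it For the rest of this section, $V\subset\C[x,y]$ is minimal and $m=\deg_xV>B$.}

Standard maps are stable under composition with de Jonqui\`eres maps on either side.
So we may make de Jonqui\`eres changes of coordinates freely, even if they do not keep $V$ polynomial.

\begin{lemma}\label{normal}
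After a de Jonqui\`eres change of coordinates, the following hold.
\begin{enumerate}
\item[(a)] $V\subset\C[x,y^{\pm1}]$, and all coefficients of $x^m$ lie in $\C y^n$ for one $n\in\Z$.
\item[(b)] $b_p=0$ for all $p$, and $T_p$ is integral for $p\ne0,\infty$.
\item[(c)] There is an integral disc over $0$ or over $\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{large}, $\Sigma$ is not moving, and its obstructed directions are contained in a set of two points.
One of these two points is finite, and so carries an integral disc.
A M\"obius transformation of $y$ sends the two points to $0$ and $\infty$, and (c) holds.
For $p\ne0,\infty$, the disc $T_p$ is integral by Lemma~\ref{unob}, since $m>d$.

The coefficients of $x^m$ are all proportional, so one $f\in V$ can be used in Def.~\ref{top} for all $p$.
Thus $b_p=b$ is independent of $p$. Also $\delta_p=0$ for almost all $p$.
Replace $x$ by $(x-b)\prod_{p\ne0,\infty}(y-p)^{\delta_p}$.
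For $p\ne0,\infty$, the disc $T_p$ is now the unit disc, and $n_p=m\delta_p-\phi_p=0$. This gives (a) and (b).
\end{proof}

\begin{notation}\label{two}
We work in the coordinates of Lemma~\ref{normal}.
Write $T,\delta,\alpha,\phi$ for the data over $\infty$ and $T',\delta',\alpha',\phi'$ for those over $0$,
and put $N=N(T)$, $N'=N(T')$. Then
\begin{equation}\label{sum}
\phi=m\delta+n,\qquad\phi'=m\delta'-n,\qquad\phi+\phi'=m(\delta+\delta').
\end{equation}
Replacing $y$ by $1/y$ exchanges the two sets of data and preserves the conclusions of Lemma~\ref{normal}.
So every statement about $T$ has a counterpart for $T'$.
\end{notation}

\begin{lemma}\label{mono}
Let $b\in\C[y^{\pm1}]$ and $r\in\Q$. If $D(\infty,b,r)$ is not polar, then $N\big(D(0,b,-r)\big)\ge m$.
\end{lemma}

\begin{proof}
Replace $x$ by $x-b$, and write $r=s/q$ in lowest terms with $q>0$.
The exponents $(i,j)$ of the monomials $x^iy^j$ occurring in $V$ satisfy $i\ge0$ and $\ell(i,j):=-si-qj\ge0$.
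So they lie in the cone spanned by $(q,-s)$ and $(0,-1)$.
Choose an integral linear form $\ell'$ with $\ell'(q,-s)=1$.
Adding a multiple of $\ell$, we arrange that $\ell'(0,-1)\ge0$.
Since $(\ell,\ell')$ is a basis of the dual lattice, there is a monomial change of coordinates with
$x^iy^j=X^{\ell(i,j)}Y^{\ell'(i,j)}$.
Then $V\subset\C[X,Y]$ and $\deg_XV=\max\ell=N(D(0,0,-r))$. The claim follows from minimality.
\end{proof}

\begin{proposition}\label{shallow}
Neither $T$ nor $T'$ is shallow. In particular $\phi\ge1$ and $\phi'\ge1$.
\end{proposition}

\begin{proof}
Suppose that $T$ is shallow. We claim that there is a non-polar disc $D(\infty,b,r)$,
where $b=0$ or $b=cy^\delta$, such that the denominator $q$ of $r$ satisfies
\begin{equation}\label{gain}
q\big(m(\delta-r)-\phi\big)<m .
\end{equation}
If $\phi=0$, take $T$ itself.
If $0<\phi<1$, take $b=0$ and $r=\lfloor\delta\rfloor$; then $\psi_\infty(0,r)$ is an integer less than $1$.
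Otherwise take a non-polar neighbor that is a disc; for it $q(\delta-r)=1/\alpha\le1$.

By \eqref{sum} we have $\delta\ge-\delta'$, so $b$ is a center of $T'$.
If $-r\ge\delta'$, then $N(D(0,b,-r))=q(-mr-n)$ is the left-hand side of \eqref{gain}, which contradicts Lemma~\ref{mono}.
Hence $-\delta'<r$, the disc $D(\infty,b,-\delta')$ is not polar, and Lemma~\ref{mono} gives $N'\ge m>B$.

By Prop.~\ref{tri}, $N'=m$ and the outward direction of $T'$ is unobstructed.
So the direction $\infty$ of $\Sigma$ is unobstructed, and Lemma~\ref{unob} gives $\phi=0$ and $\delta\in\Z$.
Since $\phi'=m/\alpha'$, \eqref{sum} gives $-\delta=\delta'-1/\alpha'$.

If $\alpha'>1$, let $b'=0$; then $\psi_0(b',-\delta)\le\phi'<m$.
If $\alpha'=1$, let $b'=c'y^{-\delta'}$ be the center of a neighbor of $T'$;
then $\psi_0(b',-\delta)<N'=m$ by Lemma~\ref{nb}(a).
In both cases $D(\infty,b',\delta)=T$ is not polar and $N(D(0,b',-\delta))<m$.
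This contradicts Lemma~\ref{mono}.
\end{proof}

A mutation has poles along a curve, so some care is needed to return to polynomials after applying it.
In the next proof this is done by carrying one integral disc through the mutation.

\begin{proposition}\label{mut}
If $T$ is mutable then $\phi<\phi'$.
\end{proposition}

\begin{proof}
Write $\delta=s/\alpha$ with $\alpha>1$, put $u=x^\alpha y^{-s}$, and let $G_c$ be non-polar.
By Lemma~\ref{nb}(c) we have $\alpha^2\phi\le m-k_0$.

\smallskip
\noindent\emph{Step 1.} We arrange that some integral disc $E$ over $0$ or $\infty$ satisfies $\ord_Eu>0$, and that
\begin{equation}\label{strict}
\alpha^2\phi<m,\qquad\text{or}\qquad\psi_0(0,r)<\phi'\ \text{ whenever }-\delta<r<\delta'.
\end{equation}

Suppose first that there is an integral disc $E=D(\infty,b,\rho)$.
By Lemma~\ref{inside}, and because $\delta\notin\Z$, we have $\rho<\delta$ and $\deg b<\delta$.
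So $\ord_Ex>-\delta$, that is, $\ord_Eu>0$.
If $k_0$ were $0$, then $f(b)$ would have degree $\phi>0$ for the $f$ of Def.~\ref{top}, and $E$ would be polar.
So $k_0>0$ and $\alpha^2\phi<m$.

Otherwise there is an integral disc $E=D(0,b,\rho)$.
Decreasing $\rho$ and truncating $b$, we may assume that $\rho<-\delta$ and $b\in\C[y^{\pm1}]$.
Lemma~\ref{inside} gives $\ord_0b\ge-\delta'$.
Write $b=b_-+b_+$, where the exponents in $b_-$ are less than $\delta$ and those in $b_+$ are greater than $\delta$.
Replace $x$ by $x-b_-$.
The discs $T$ and $T'$ still have center $0$.
The divisor $G_c$ is also unchanged: $b_-/x$ is regular at the point $u=c$ of $T$ and vanishes along $T$,
so the new $u-c$ and $1/w$ are local coordinates at that same point.
Now $E=D(0,b_+,\rho)$, so $\ord_Ex>\delta$ and $\ord_Eu>0$.
The convex function $\psi_0(b_+,\cdot)$ vanishes at $\rho$ and agrees with $\psi_0(0,\cdot)$ for $r>-\delta$.
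Since $\phi'>0$, this gives the second alternative in \eqref{strict}.

\smallskip
\noindent\emph{Step 2.} Put $h=1-u/c$ and apply the mutation
$$
X=xh^s,\qquad Y=yh^\alpha,\qquad\text{for which}\quad X^\alpha Y^{-s}=u .
$$
Give $x^iy^j$ the degree $si+\alpha j$.
The homogeneous part of degree $k$ of a member of $V$, if nonzero, has the form $x^{i_0}y^{j_0}P(u)$,
where $i_0\ge0$ and $P$ is a polynomial with $P(0)\ne0$. In the new coordinates it equals
$$
X^{i_0}Y^{j_0}\,P(u)\,h^{-k}.
$$
By \eqref{Gc}, $h^k$ divides $P$ when $k>0$. So $V\subset\C[X,Y^{\pm1}]$,
and the degree in $X$ of this part is its degree in $x$ minus $\alpha k$.
Taking the maximum over the monomials $x^iy^j$ of $V$, we find
$$
\deg_XV=\max\big(i-\alpha(si+\alpha j)\big)=\alpha^2\,\psi_0(0,r_1),\qquad r_1=\alpha^{-2}-\delta .
$$
As $\ord_Eu>0$, we have $\ord_Eh=0$, hence $\ord_EY=\ord_Ey=\pm1$.
By Lemma~\ref{present}, a de Jonqui\`eres change of $(X,Y)$ makes $V$ a space of polynomials.
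Minimality therefore gives $\alpha^2\psi_0(0,r_1)\ge m$.

\smallskip
\noindent\emph{Step 3.} If $r_1\ge\delta'$, then $\alpha^2\psi_0(0,r_1)=\alpha^2(mr_1-n)=m-\alpha^2\phi<m$, which is excluded.
So $-\delta<r_1<\delta'$, and
$$
\alpha^2\phi\ \le\ m\ \le\ \alpha^2\psi_0(0,r_1)\ \le\ \alpha^2\phi' .
$$
By \eqref{strict}, the first or the last inequality is strict.
\end{proof}

\begin{example}
Continuation of Ex.~\ref{Jan}. Here $r_1=3/4\ge\delta'=3/5$,
so the mutation of Step~2 lowers the degree in $x$ of $F_J$ from $16$ to $16-\alpha^2\phi=12$.
\end{example}

\section{Global structure: reduction to bounded degree}\label{S5}

\begin{proposition}\label{bound}
Suppose that $V\subset\C[x,y]$ is minimal and that $m>B$. With Notation~\ref{two},
$$
1\le\phi,\phi'\le B,\qquad N,N'<2B,\qquad m<4B^2 .
$$
\end{proposition}

\begin{proof}
We may assume that $\phi\le\phi'$. By Prop.~\ref{shallow}, neither disc is shallow and $\phi\ge1$.
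By Prop.~\ref{mut}, $T'$ is not mutable.
The number $\delta+\delta'$ is positive, hence at least $1/(\alpha\alpha')$, so \eqref{sum} gives
\begin{equation}\label{mN}
m\le\alpha\alpha'(\phi+\phi')\le2\alpha N' .
\end{equation}
If $T$ is mutable, the last inequality is strict by Prop.~\ref{mut}, and $\alpha N\le m$ by Lemma~\ref{nb}(c); hence $N<2N'$.
If the outward direction of $T$ is unobstructed, then $N\mid N'$.
So Prop.~\ref{tri} yields
\begin{equation}\label{NN}
N\le B\qquad\text{or}\qquad N<2N' .
\end{equation}

Suppose that $N'>B$. By Prop.~\ref{tri}, the outward direction of $T'$ is unobstructed.
Thus $N'$ divides $N(D)$ for every disc $D$ over $\infty$.
In particular $N'\mid N$, so $N>B$, and \eqref{NN} forces $N=N'$.
The disc $T$ is not moving, so it has a neighbor $G$ that is a disc.
Now $N(G)$ is divisible by $N$ and less than $N$, so $N(G)=0$.
This makes $T$ shallow, a contradiction.

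Hence $1\le\phi\le\phi'\le N'\le B$, and $N<2B$ by \eqref{NN}.
Finally $\alpha\le\alpha\phi=N$, so \eqref{mN} gives $m\le2NN'<4B^2$.
\end{proof}

It remains to bound the degree in $y$.

\begin{lemma}\label{ydeg}
Suppose that $V\subset\C[x,y]$ and $m\ge1$.
After a de Jonqui\`eres change of coordinates that fixes $y$, we have $V\subset\C[x,y]$ and:
\begin{enumerate}
\item[(a)] for $p\ne\infty$, $0\le n_p\le m\max(1,\phi_p)$, and $n_p=0$ if $T_p$ is integral;
\item[(b)] $\deg_yV\le\max\big(\phi_\infty,\ H\cdot\Sigma+\sum_{p\ne\infty}n_p\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An integral disc over a finite point $p$ has radius at most $n_p/m$.
Choose one of largest radius, $D(p,\beta_p,r_p)$. Then $r_p\ge0$, and for almost all $p$ we can take the unit disc.
Let $\beta$ be the sum over $p$ of the principal parts of $\beta_p$ at $p$, and replace $x$ by $(x-\beta)\prod(y-p)^{r_p}$.
The chosen discs become the unit discs, so $V\subset\C[x,y]$.
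After also subtracting a polynomial in $y$ from $x$, we have $\ord_\infty b_\infty>0$.

(a) If $\phi_p=0$, then $D(p,b_p,\lfloor\delta_p\rfloor)$ is integral, so $\delta_p<1$ by maximality.
Thus $n_p=m\delta_p<m$, and $n_p=0$ if $\delta_p\in\Z$.
If $\phi_p>0$, then $T_p=D(p,0,\delta_p)$ by Lemma~\ref{inside}.
We have $\psi_p(0,0)=0$, and $\psi_p(0,1)\ge1$ by maximality.
By convexity, $\phi_p\ge\delta_p$ when $\delta_p\ge1$. So $n_p\le m\delta_p\le m\max(1,\phi_p)$.

(b) We have $\deg_yV=\psi_\infty(0,0)=\psi_\infty(b_\infty,0)$.
This equals $-n_\infty$ if $\delta_\infty\le0$, and is at most $\phi_\infty$ otherwise.
The coefficients of $x^m$ define a linear system of degree $-n_\infty$ on $\Sigma$.
Its fixed part has degree $\sum_{p\ne\infty}n_p$, and its moving part has degree $H\cdot\Sigma$.
\end{proof}

\begin{theorem}\label{main}
There is a finite sequence of standard changes of coordinates, after each of which $V$ is a space of polynomials,
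with the following properties.
Each change except the last lowers $\deg_xV$, the last is a de Jonqui\`eres map, and in the final coordinates:
\begin{enumerate}
\item[(a)] if $B=0$ then $V=\langle1,y\rangle$;
\item[(b)] if $B\ge1$ then $\deg_xV<(2B)^2$ and $\deg V\le(2B)^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
We lower $m=\deg_xV$ by standard maps as long as this is possible among polynomials. So we may assume that $V$ is minimal.
If $m=0$ then $V\subset\C[y]$; the general member is irreducible, so $V=\langle1,y\rangle$ and $B=0$.
Conversely, if $B=0$ then $m=0$, since Prop.~\ref{bound} excludes $m>0$. This proves (a).

Assume that $1\le m\le B$, and use the coordinates of Lemma~\ref{ydeg}.
By Prop.~\ref{tri} we have $\phi_p\le B$ for all $p$, so $n_p\le mB$ for finite $p$.
If $n_p>0$ then, by Lemma~\ref{unob}, either the direction $p$ of $\Sigma$ is obstructed, or $T_p$ is moving with $N(T_p)\ge m$.
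By Thm~\ref{key}(a) and \eqref{d}, there are at most $(4m+4g-4+d)/m$ such points. Also $H\cdot\Sigma\le d$. Hence
$$
\deg V\le m+\deg_yV\le2B+B(4m+4g-4+d)\le6B^2\le(2B)^3 .
$$

Assume that $m>B\ge1$. Then $m<4B^2$ by Prop.~\ref{bound}.
Pass to the coordinates of Lemma~\ref{normal}, with an integral disc over $0$.
Make $V$ polynomial as in the proof of Lemma~\ref{present}, without changing $y$, and apply Lemma~\ref{ydeg}.
The discs $T_p$ with $p\ne0,\infty$ are integral, $H\cdot\Sigma=0$, and $\phi_0,\phi_\infty\le B$.
So $\deg_yV\le mB$ and $\deg V\le m(B+1)\le(2B)^3$.
\end{proof}

Theorem~\ref{B} is the case $V=\langle1,P,Q\rangle$ of Thm~\ref{main}, where $F=(P,Q)$.
Theorem~\ref{A}(b) is the case $V=\langle1,f\rangle$ with $g\ge1$, for which $B=6g$.

\section{The cases $B=0$ and $B=1$}\label{S6}

If $f$ is a rational polynomial, then $V=\langle1,f\rangle$ has $B=0$.
By Thm~\ref{main}(a), $f$ is a polynomial of degree one in $y$ in the final coordinates.
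An affine change of $y$, which can be absorbed in the last de Jonqui\`eres map, gives $f_0=y$.
This proves Theorem~\ref{A}(a).

Now let $F=(P,Q)$ be a birational morphism $\C^2\to\C^2$ and $V=\langle1,P,Q\rangle$. Then $g=0$ and $d=B=1$.

\begin{lemma}\label{one}
If $B=1$ and $V$ is minimal, then $\deg_xV=1$.
\end{lemma}

\begin{proof}
We have $m\ge1$ because $B\ne0$. Suppose that $m>1$. Prop.~\ref{bound} gives $N=N'=1$.
By \eqref{d}, one of $T,T'$ is not moving. By Lemma~\ref{nb}(a), none of its neighbors is polar, so it is shallow.
This contradicts Prop.~\ref{shallow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cc}]
A standard change of coordinates that keeps $V$ polynomial writes $F=F_1\circ\sigma$, where $F_1$ is again a birational morphism.
By Lemma~\ref{one}, it therefore suffices to factor $F$ when $P$ and $Q$ have degree at most one in $x$.

In that case $F$ maps a general line $y=\text{const}$ bijectively onto a line.
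Since $F$ is birational, a general point of the target lies on the image line for exactly one value of $y$.
So these lines form a pencil, parametrized birationally by $y$.
Hence there are an affine automorphism $A$ and a M\"obius transformation $h$
such that $A^{-1}\circ F=(P_1,Q_1)$ satisfies $Q_1=h(y)$ or $P_1/Q_1=h(y)$.

In the first case $(P_1,Q_1)$ is a de Jonqui\`eres map.
In the second it is the de Jonqui\`eres map $(Q_1,h(y))$ followed by the monomial map $(xy,x)$.
In both cases $A^{-1}\circ F$ is standard.
The map $A$ is standard as well, being either triangular or a product of two triangular affine maps with $(y,x)$ between them.
So $F=A\circ(A^{-1}\circ F)$ is a factorization of the required kind.
\end{proof}

\end{document}
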